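# The Optimal Rate in the High-Dimensional Central Limit Theorem for Rectangles: Arbitrary Covariance via Entropic Smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian approximation over rectangles underlies much of simultaneous inference in high dimensions. For a normalized sum of $n$ independent random vectors in $\mathbb R^p$ with entries bounded by $B$, we show that the approximation error is at most $CB\,\mathsf w\log(p)/\sqrt n$. Here $\mathsf w\le c\sqrt{\log p}$ is the expected sup norm of the Gaussian vector, and nothing is assumed about the covariance matrix beyond a unit diagonal. This matches known lower bounds and proves a conjecture of Chernozhukov, Chetverikov, Kato and Koike. For sub-exponential ($q=1$) or sub-Gaussian ($q=2$) entries with Orlicz norm at most $\nu$, we show that the worst-case error has exact order $\min\{1,\nu\log^{3/2}(p)\log^{1/q}(n)/\sqrt n\}$. The main new tool is a nonlinear smoothing operation, in which each face of the rectangle moves according to the logarithm of its own Gaussian surface measure.

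## 1. Introduction

Many procedures in high-dimensional statistics rely on replacing a sum $S_n=n^{-1/2}\sum_{i=1}^nX_i$ of independent centered random vectors in $\mathbb R^p$ by a Gaussian vector $Y$ with the same covariance matrix. Chernozhukov, Chetverikov and Kato (2013, 2017) discovered that the error of this replacement over rectangles depends on $p$ only through $\log p$. Finding its exact order has since been a central problem.

The first rates close to $n^{-1/2}$ for general laws required the smallest eigenvalue $\rho$ of the correlation matrix to be positive. Following Fang and Koike (2021), Lopes (2022, Theorem 2.1) considered i.i.d. vectors whose standardized entries have $\psi_q$-norm at most $\nu$, and obtained the bound
$$
\frac{C\nu^4\log^{r_q}(pn)\log(n)}{\rho^{3/2}\sqrt n},\qquad r_1=6,\quad r_2=4. \tag{1.1}
$$
This was refined by Kuchibhotla and Rinaldo (2020) and by Chernozhukov, Chetverikov and Koike (2023). For entries bounded by $B$, Aronow and Lopatto (2026) reached $CB\log^{3/2}(p)/(\rho\sqrt n)$.

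Lopes (2022) also asked what happens without a condition on the covariance matrix. For several years the best rate was near $n^{-1/4}$ (Chernozhukov, Chetverikov, Kato and Koike, 2022), apart from structured cases such as that of Fang, Koike, Liu and Zhao (2023). Gao and Zhang (2026) improved it to near $n^{-1/3}$, and two independent papers then attained near $n^{-1/2}$. Lopes and Masini (2026) proved the bound $C\nu\log^3(pn)\log(n)/\sqrt n$ for sub-Gaussian entries. Chernozhukov, Chetverikov, Kato and Koike (2026), cited below as CCKK, proved for bounded entries the bound
$$
\frac{CB\,\mathsf w\log(p)}{\sqrt n}\cdot\min\Big\{\log\Big(\frac{\sqrt n}{B\sqrt{\log p}}\Big),\,\log p\Big\}^{1/2},\qquad \mathsf w=\mathbb E\|Y\|_\infty . \tag{1.2}
$$
They showed that the first factor is unavoidable, and conjectured that the second can be removed. Our first result (Theorem 2.1) proves this conjecture. The other two (Theorems 2.2 and 2.3) replace (1.1) by a bound that is free of $\rho$ and is optimal in $n$, $p$ and $\nu$ simultaneously.

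The proof interpolates between $S_n$ and $Y$. When the Gaussian part of the interpolation has variance $t$, the main error is a Fisher information attached to the faces of the rectangle. Its worst-case size is of order $\mathsf w\log(p)/t$, and integrating in $t$ produces an extra logarithm. We cancel this information instead of estimating it. For this purpose the test function is modified by a convolution of infimal type with an exponential penalty, an operation we call *entropic smoothing*. The modified function violates the heat equation by a multiple of the same Fisher information, with a sign that we are free to choose. Each face moves by at most a multiple of $B\log(p)/\sqrt n$, and this cost is paid only at the ends of the time interval.

Several other ingredients come from earlier work. Logistic test functions and the role of $\mathsf w$ appear in CCKK. Combining a wide smoothing layer with Gaussian convolution goes back to Chernozhukov, Chetverikov and Koike (2023). The log-concavity of facet functions, and the resulting split into an information term and a curvature term, are used by Lopes and Masini (2026). Our estimate for intersections of two faces follows the geometric method of Nazarov (2003), related versions of which appear in Fang, Koike, Liu and Zhao (2023) and Gao and Zhang (2026).

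*Notation.* We put $\log t=\max\{\ln t,1\}$, and write $c$ for positive absolute constants that may change between occurrences. The Orlicz norm is $\|U\|_{\psi_q}=\inf\{s>0:\mathbb E e^{|U/s|^q}\le2\}$. The class $\mathscr R$ consists of all products of $p$ intervals. Inequalities between vectors are coordinatewise, $\mathbf 1$ is the all-ones vector, and $\partial_v$ is the derivative in direction $v$. For a covariance matrix $\Sigma$, the $j$th column is $\Sigma_j$, and $\mathcal LF=\operatorname{tr}(\Sigma\nabla^2F)$.

*Outline.* Section 2 states the results. Section 3 reduces Theorem 2.1 to two propositions, which are proved in Sections 5 and 6 after some preparation in Section 4. Sections 7 and 8 prove Theorems 2.2 and 2.3. Section 9 contains three background lemmas.

## 2. Main results

Throughout this section, $X_1,\dots,X_n\in\mathbb R^p$ are independent and centered, and $S_n=n^{-1/2}\sum_iX_i$ has a covariance matrix $\Sigma$ with ones on the diagonal. This normalization is harmless when the variances are positive, because $\mathscr R$ is invariant under diagonal scaling. The matrix $\Sigma$ may be singular. We let $Y\sim N(0,\Sigma)$ and $\mathsf w=\mathbb E\|Y\|_\infty$, so that $1/2\le\mathsf w\le c\sqrt{\log p}$.

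**Theorem 2.1 (Bounded entries).** *There is an absolute constant $C$ such that, for all $n,p\ge1$, if $\max_i\|X_i\|_\infty\le B$ almost surely, then*
$$
\sup_{A\in\mathscr R}\big|\mathbb P(S_n\in A)-\mathbb P(Y\in A)\big|\le\frac{CB\,\mathsf w\log(p)}{\sqrt n}.
$$

*Remarks.* In particular, the error is at most $CB\log^{3/2}(p)/\sqrt n$, which is the bound of Aronow and Lopatto (2026) without the factor $1/\rho$. The examples of CCKK attain the order $B\mathsf w\log(p)/\sqrt n$ with $\mathsf w$ ranging from a constant to $\sqrt{\log p}$.

**Theorem 2.2 (Sub-exponential and sub-Gaussian entries).** *There is an absolute constant $C$ such that, for all $n,p\ge1$ and $q\in\{1,2\}$, if $\max_{i,j}\|X_{ij}\|_{\psi_q}\le\nu$, then*
$$
\sup_{A\in\mathscr R}\big|\mathbb P(S_n\in A)-\mathbb P(Y\in A)\big|\le\frac{C\nu\,\mathsf w\log(p)\log^{1/q}(n)}{\sqrt n}.
$$

The factor $\log^{1/q}(n)$ arises from truncation. The next result shows that it is necessary.

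**Theorem 2.3 (Lower bound).** *There is an absolute constant $c>0$ such that, for all $n\ge1$, $p\ge2$, $\nu\ge4$ and $q\in\{1,2\}$, there are i.i.d. vectors satisfying the conditions of Theorem 2.2 for which*
$$
\sup_{A\in\mathscr R}\big|\mathbb P(S_n\in A)-\mathbb P(Y\in A)\big|\ge c\min\Big\{1,\frac{\nu\log^{3/2}(p)\log^{1/q}(n)}{\sqrt n}\Big\}.
$$

*Remarks.* Theorem 2.2 improves (1.1) in each of $n$, $p$, $\nu$ and $\rho$, and it does not require identical distributions. For fixed $\nu$ and polynomially growing $p$, it improves the sub-exponential bound of CCKK by a factor of order $\sqrt{\log n}$. The examples in Theorem 2.3 have singular or nearly singular covariance matrices. We do not determine whether $\log^{1/q}(n)$ can be removed under the additional assumption that $\rho$ is bounded below.

## 3. The main steps in the proof of Theorem 2.1

*Preliminary comments.* Write $\xi_i=X_i/\sqrt n$, $S=\sum_i\xi_i$, $\delta=B/\sqrt n$ and $L=\log p$. The desired bound is $C\delta\mathsf wL$. Every rectangle is an increasing union of compact ones, and a compact rectangle for $S$ is a lower orthant for $(S,-S)$. Passing to $(S,-S)$ doubles $p$ and changes neither $\delta$ nor $\mathsf w$. Hence it suffices to bound
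$$
\mathsf D=\sup_{z\in\mathbb R^p}|\mathbb P(S\le z)-\mathbb P(Y\le z)|.
$$
We may also assume that $\Sigma$ is invertible. Indeed, we can add the summand $a\varepsilon$, where $\varepsilon$ is a vector of independent signs, divide by $\sqrt{1+a^2}$, and let $a\to0$. The bound passes to the limit at continuity points, and then everywhere by right-continuity.

Let $\kappa>0$ be a small absolute constant, on which the constants $c$ will not depend. Define
$$
\beta=\kappa/\delta,\qquad \ell=L/\beta,\qquad \bar{\mathsf w}=\mathsf w+\mathsf D/\ell .
$$
We assume $\ell\le1$, since otherwise the theorem holds with $C=2/\kappa$.

*Interpolation.* Take $Y$ independent of $S$. For $b\in\mathbb R^p$ and $t\in[0,1]$, define
$$
f(x)=\Big(1+\sum_{j=1}^pe^{\beta(x_j-b_j)}\Big)^{-1/L},\qquad u(t,x)=\mathbb Ef(x+\sqrt tY),
$$
$$
V_t=\sqrt{1-t}\,S,\qquad \varphi(t)=\mathbb E\,u(t,V_t).
$$
Then $\partial_tu=\frac12\mathcal Lu$, $\varphi(0)=\mathbb Ef(S)$ and $\varphi(1)=\mathbb Ef(Y)$.

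Let $\mathsf e_1,\dots,\mathsf e_p$ be standard exponential variables and let $\Gamma$ be a gamma variable with shape $1/L$, independent of each other and of everything else. Put $\Xi_j=\beta^{-1}\ln(\mathsf e_j/\Gamma)$. The formula $\mathbb Ee^{-s\Gamma}=(1+s)^{-1/L}$ gives
$$
f(x)=\mathbb P(x\le b+\Xi). \tag{3.1}
$$

**Lemma 3.1.** $\mathsf D\le2\sup_b|\varphi(0)-\varphi(1)|+c\ell\mathsf w$.

*Proof.* We have $\mathbb P(|\ln\mathsf e_j|>s)\le2e^{-s}$ and $\mathbb P(|\ln\Gamma|>s)\le ce^{-s/L}$. Thus $\mathbb P(\|\Xi\|_\infty\le m)\ge3/4$ for some $m\le c\ell$.

Let $\Delta(z)=\mathbb P(S\le z)-\mathbb P(Y\le z)$, so that $\varphi(0)-\varphi(1)=\mathbb E\Delta(b+\Xi)$. On the event $\|\Xi\|_\infty\le m$, Lemma 9.1 gives
$$
\Delta(z+m\mathbf 1+\Xi)\ge\Delta(z)-2m\mathsf w,\qquad \Delta(z-m\mathbf 1+\Xi)\le\Delta(z)+2m\mathsf w.
$$
Off this event we use $|\Delta|\le\mathsf D$. Taking the supremum over $z$ yields $\sup_b|\varphi(0)-\varphi(1)|\ge\mathsf D/2-2m\mathsf w$. ∎

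The next two propositions hold for every $b$, provided that $\kappa$ is small enough. The first is the core of the paper. The second has polynomial dependence on $p$, and is needed only when $\log(1/\ell)$ is much larger than $L$.

**Proposition 3.2.** *For $0\le t_1\le t_2\le1$,*
$$
|\varphi(t_2)-\varphi(t_1)|\le c\,\delta\,\bar{\mathsf w}\Big(L+\ln\frac{t_2+\ell^2}{t_1+\ell^2}\Big).
$$

**Proposition 3.3.** *For $0<t\le1/2$,*
$$
|\varphi'(t)|\le ce^{4L}\big(\delta t^{-3/4}+\delta^2t^{-3/2}\big).
$$

### 3.1. Proof of Theorem 2.1

Put $t_1=\ell^2e^{8L}$ and $t_2=e^{-16L}$. If $t_1\ge t_2$, then $\ell^{-2}\le e^{24L}$, and we apply Proposition 3.2 on $[0,1]$.

Otherwise we apply Proposition 3.2 on $[0,t_1]$ and on $[t_2,1]$, where the logarithm is again at most $cL$. On the remaining interval, Proposition 3.3 gives
$$
|\varphi(t_2)-\varphi(t_1)|\le ce^{4L}\big(\delta t_2^{1/4}+\delta^2t_1^{-1/2}\big)\le c\delta .
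$$
In both cases,
$$
|\varphi(0)-\varphi(1)|\le c\delta L\bar{\mathsf w}=c\delta L\mathsf w+c\kappa\mathsf D.
$$
By Lemma 3.1, $\mathsf D\le c\kappa^{-1}\delta L\mathsf w+c\kappa\mathsf D$. For small $\kappa$, the last term is absorbed into the left side. ∎

## 4. Preparatory items

From now on, $t\in(0,1)$ is often suppressed, and we write $V=V_t$.

### 4.1. Facet functions

Let $\pi_j(x)=e^{\beta(x_j-b_j)}/(1+\sum_ke^{\beta(x_k-b_k)})$. For $j\ne k$,
$$
f_j:=-\partial_jf=\pi_jf/\ell,\qquad f_{jk}:=\partial_j\partial_kf=(1+1/L)\beta\pi_kf_j .
$$
Since $\pi_jf\le e^{-|x_j-b_j|/\ell}$, it follows that
$$
f_j(x)\le\ell^{-1}e^{-|x_j-b_j|/\ell},\qquad f_{jk}(x)\le2L\ell^{-2}e^{-(|x_j-b_j|+|x_k-b_k|)/(2\ell)}. \tag{4.1}
$$
The *facet functions* are $g_j=-\partial_ju>0$. We write $g=(g_1,\dots,g_p)$ and
$$
g_{jk}=\partial_j\partial_ku,\qquad G=\sum_jg_j=-\partial_{\mathbf 1}u,\qquad a_j=\nabla\ln g_j,\qquad I_j=g_j\,a_j^\top\Sigma a_j,\qquad I=\sum_jI_j .
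$$
The quantity $I$ is the Fisher information mentioned in the introduction.

**Lemma 4.1.** *Each $\ln g_j$ is concave, and for $v\in\mathbb R^p$ and $s\ge0$,*
$$
\|a_j\|_1\le3\beta,\quad \partial_v^2\ln g_j\ge-2\beta^2\|v\|_\infty^2,\quad \sum_{k\ne j}g_{jk}\le2\beta g_j,\quad G(x+s\mathbf 1)\ge e^{-s/\ell}G(x).
$$

*Proof.* Up to a constant, $\ln f_j=\beta x_j-(1+1/L)\ln(1+\sum_ke^{\beta(x_k-b_k)})$. This gives the concavity and the first three inequalities for $f_j$ and $f_{jk}$. The fourth holds for $\sum_jf_j=(f/\ell)\sum_j\pi_j$, because $\sum_j\pi_j$ increases along $\mathbf 1$ and $\partial_{\mathbf 1}\ln f\ge-1/\ell$.

All five properties survive Gaussian convolution. For concavity this is the theorem of Prékopa (1973) that marginals of log-concave functions are log-concave. For the second inequality, note that $s\mapsto e^{\beta^2\|v\|_\infty^2s^2}f_j(x+sv)$ is log-convex, and that mixtures of log-convex functions are log-convex. The other three follow by averaging. ∎

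### 4.2. Localization near the boundary

Define
$$
\mu=(t+\ell^2)^{-1/2},\qquad \chi_j(x)=\mu e^{-\mu|x_j-b_j|/2}.
$$
Because $\mu|z|\le|z+\sqrt ts|/\ell+|s|$ for real $z$ and $s$, and $\min\{1/\ell,1/\sqrt t\}\le2\mu$, we have
$$
\int_{\mathbb R}\ell^{-1}e^{-|x_j-b_j+\sqrt ts|/\ell}e^{-s^2/4}\,ds\le c\chi_j(x). \tag{4.2}
$$

**Lemma 4.2.** *Pointwise, $g_j\le c\chi_j$ and*
$$
\sqrt t\,|\partial_{\Sigma_j}g_j|\le c\min\{\chi_j,\ \sqrt L\,g_j+e^{-3L}\chi_j\},\qquad I_j\le cL^2\mu^2(g_j\chi_j)^{1/2}.
$$

*Proof.* By (4.1) and (4.2), $\mathbb E[e^{Y_j^2/4}f_j(x+\sqrt tY)]\le c\chi_j(x)$. Gaussian integration by parts gives
$$
\partial_{\Sigma v}g_j(x)=t^{-1/2}\,\mathbb E[(v\cdot Y)f_j(x+\sqrt tY)].
$$
The first two claims follow, since $|s|\le c\sqrt L+e^{-3L}e^{s^2/4}$.

If $v^\top\Sigma v=1$, then $\mathbb E[(v\cdot Y)^4\mid Y_j]\le c(1+Y_j^4)$. Hölder's inequality and (4.1) then give $|\partial_{\Sigma v}g_j|\le ct^{-1/2}g_j^{3/4}\chi_j^{1/4}$. Maximizing over $v$ shows that $I_j\le ct^{-1}(g_j\chi_j)^{1/2}$. We also have $I_j\le9\beta^2g_j$, and $\min\{\beta^2,1/t\}\le2L^2\mu^2$. ∎

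**Lemma 4.3.** *Let $y$ be a random vector with $\|y-V\|_\infty\le\ell$. For every $s\in\mathbb R$,*
$$
\mathbb EG(y+s\mathbf 1)\le c\bar{\mathsf w},\qquad \mathbb E\chi_j(y)\le\mathbb E(\mu\chi_j(y))^{1/2}\le c,\qquad \mathbb E\chi_j(y)^2\le ct^{-1/2}.
$$

*Proof.* By Lemma 4.1, $G(x)\le(e/\ell)\{u(x)-u(x+\ell\mathbf 1)\}$. Since $u$ decreases in each coordinate,
$$
G(y+s\mathbf 1)\le(e/\ell)\big\{u(V+(s-\ell)\mathbf 1)-u(V+(s+2\ell)\mathbf 1)\big\}.
$$
The distribution functions of $V+\sqrt tY$ and $Y$ differ by at most $\mathsf D$, as is seen by conditioning on the Gaussian part. By (3.1) and Lemma 9.1, the expectation of the right side is at most $(e/\ell)(3\ell\mathsf w+2\mathsf D)$.

Next, $\chi_j\le(\mu\chi_j)^{1/2}$, and $(\mu\chi_j(y))^{1/2}\le c\mu e^{-\mu|V_j-b_j|/4}$. This is bounded when $t\ge1/2$. When $t\le1/2$, apply Lemma 9.2 on consecutive intervals of length $2/\mu$. The last claim follows from $\chi_j\le t^{-1/2}$. ∎

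### 4.3. An exchangeable pair

Let $(\xi_i')$ and $(\xi_i'')$ be independent copies of $(\xi_i)$. For a smooth scalar or vector function $F$, define
$$
h_i=\sqrt{1-t}\,(\xi_i'-\xi_i),\qquad R_iF=F(V+h_i)-F(V)-\partial_{h_i}F(V).
$$
Exchanging $\xi_i$ and $\xi_i'$ shows that $\mathbb E[\xi_{ij}F(V)]=\mathbb E[\xi'_{ij}F(V+h_i)]$. Since $\xi_i'$ is centered and independent of $(V,\xi_i)$, summing over $i$ gives
$$
\mathbb E[S_jF(V)]=\sqrt{1-t}\;\mathbb E\,\partial_{\Sigma_j}F(V)+\sum_i\mathbb E[\xi'_{ij}R_iF]. \tag{4.3}
$$
Taking $F=\partial_j\Psi$ and summing over $j$, we find that every smooth function $\Psi(t,x)$ satisfies
$$
\frac d{dt}\mathbb E\Psi(t,V_t)=\mathbb E\Big[\big(\partial_t\Psi-\tfrac12\mathcal L\Psi\big)(V)\Big]-\frac1{2\sqrt{1-t}}\sum_i\mathbb E[\xi_i'\cdot R_i\nabla\Psi]. \tag{4.4}
$$

## 5. Entropic smoothing, and the proof of Proposition 3.2

### 5.1. The modified test function

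Let $K\ge1$ be an absolute constant to be chosen in Section 5.4. We assume that $K\kappa$ is smaller than a suitable absolute constant. Until $K$ is chosen, the constants $c$ do not depend on it. Put
$$
\epsilon\in\{K\delta,-K\delta\},\qquad \eta=\mu e^{-4L}.
$$
Define $y=y(t,x)$ by the equations
$$
y_j=x_j+\epsilon\ln\big(1+g_j(y)/\eta\big),\qquad j=1,\dots,p. \tag{5.1}
$$
As a function of $y$, the right side has Lipschitz constant at most $3\beta|\epsilon|\le1/2$ in the sup norm. So there is a unique solution, which is smooth in $(t,x)$ and $2$-Lipschitz in $x$. Since $g_j\le c\mu$,
$$
\|y-x\|_\infty\le c|\epsilon|L\le\ell. \tag{5.2}
$$
Writing $w=y-x$, define
$$
\Psi(t,x)=u(t,x+w)+\epsilon\eta\sum_j\big(e^{w_j/\epsilon}-1-w_j/\epsilon\big). \tag{5.3}
$$
By (5.1), the last term is $\epsilon$ times a number in $[0,G(y)]$. Moreover, (5.1) says that the right side of (5.3) is stationary in $w$. First derivatives of $\Psi$ may therefore be computed with $w$ held fixed. Using $\partial_t\eta=-\mu^2\eta/2$, we obtain
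$$
\nabla\Psi(x)=-g(y),\qquad \big|\partial_t\Psi(x)-\tfrac12\mathcal Lu(y)\big|\le\tfrac12|\epsilon|\mu^2G(y). \tag{5.4}
$$

Let $H=\nabla^2u(y)$, $\Lambda=\operatorname{diag}(g_j(y)+\eta)$ and $M=\Lambda^{-1}H$. The absolute row sums of $\epsilon M$ are at most $1/2$. Differentiating (5.1) and the first identity in (5.4) gives
$$
\nabla^2\Psi(x)=H(\mathrm{Id}+\epsilon M)^{-1}. \tag{5.5}
$$

**Lemma 5.1.** *For $t\in[0,1]$, we have $|\mathbb E\Psi(t,V_t)-\varphi(t)|\le c|\epsilon|L\bar{\mathsf w}$. In addition,*
$$
\operatorname{sgn}(\epsilon)\big(\partial_t\Psi-\tfrac12\mathcal L\Psi\big)(x)\ge|\epsilon|\Big(\frac13\sum_j\frac{g_j}{g_j+\eta}I_j-\frac{\mu^2}2G\Big)(y).
$$

*Proof.* With $m=c|\epsilon|L$, monotonicity and (5.2) give $|u(y)-u(x)|\le\int_{-m}^mG(x+s\mathbf 1)\,ds$. The first claim follows from Lemma 4.3, and extends to $t\in\{0,1\}$ by continuity.

The matrix $M$ is self-adjoint for the inner product $\langle v,v'\rangle_\Lambda=v^\top\Lambda v'$, and the spectrum of $\epsilon M$ lies in $[-1/2,1/2]$. By (5.5),
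$$
\epsilon^{-1}v^\top(H-\nabla^2\Psi)v=\big\langle Mv,(\mathrm{Id}+\epsilon M)^{-1}Mv\big\rangle_\Lambda\ge\frac23\sum_j\frac{(\nabla g_j(y)\cdot v)^2}{g_j(y)+\eta}.
$$
Average over $v\sim N(0,\Sigma)$ and use (5.4). ∎

### 5.2. The remainder

In expectations below, $y$ means $y(t,V)$. The symbol $\nabla G(y)$ denotes the gradient of $G$ evaluated at the point $y$.

**Lemma 5.2.** *There is an absolute constant $c_0$, not depending on $K$, such that*
$$
\sum_i\mathbb E\|R_i\nabla\Psi\|_1\le c_0\sqrt{1-t}\;\mathbb E\big[I(y)+|S\cdot\nabla G(y)|\big].
$$

*Proof.* For a fixed $i$, let $x^1=V$, and let $x^2$ and $x^3$ be obtained from $V$ by replacing $\xi_i$ with $\xi_i'$ and $\xi_i''$, respectively. These three points are exchangeable. Put $y^k=y(t,x^k)$, and define
$$
d_j^{km}=\ln\frac{g_j(y^m)}{g_j(y^k)},\qquad \tilde d_j^{km}=\ln\frac{g_j(y^m)+\eta}{g_j(y^k)+\eta},\qquad \gamma_j^{km}=a_j(y^k)\cdot(y^m-y^k)-d_j^{km}.
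$$
We have $\|y^m-y^k\|_\infty\le4\delta$. Lemma 4.1 and (5.1) imply
$$
|\tilde d_j^{km}|\le|d_j^{km}|\le12\kappa,\qquad 0\le\gamma_j^{km}\le16\kappa^2,\qquad y^m-y^k=x^m-x^k+\epsilon\tilde d^{km}. \tag{5.6}
$$
Superscripts are omitted when $(k,m)=(1,2)$, and functions without an argument are evaluated at $y^1$. Write $\zeta=y^2-y^1$ and $\Delta g=g(y^2)-g(y^1)$, so that $|\Delta g_j|\le2g_j|d_j|$. Define
$$
\mathcal A=\sum_i\mathbb E\sum_jg_jd_j^2,\qquad \mathcal B=\sum_i\mathbb E\sum_jg_j\gamma_j .
$$

*Step 1: reduction to $\mathcal A+\mathcal B$.* Let $r=\Delta g+H\zeta$ and $r'=\Delta g-\Lambda\tilde d$. Their entries are
$$
r_j=g_j(e^{d_j}-1-d_j-\gamma_j),\qquad r_j'=(g_j+\eta)(e^{\tilde d_j}-1-\tilde d_j).
$$
Hence $|r_j|\le g_j(d_j^2+\gamma_j)$ and $|r'_j|\le c(\Delta g_j)^2/(g_j+\eta)\le cg_jd_j^2$. By (5.6),
$$
h_i=\zeta-\epsilon\tilde d=(\mathrm{Id}+\epsilon M)\zeta-\epsilon\Lambda^{-1}(r-r').
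$$
Combining this with (5.4) and (5.5) gives
$$
-R_i\nabla\Psi=\Delta g+H(\mathrm{Id}+\epsilon M)^{-1}h_i=r-\epsilon H(\mathrm{Id}+\epsilon M)^{-1}\Lambda^{-1}(r-r').
$$
The matrix in (5.5) is symmetric. Thus $\epsilon H(\mathrm{Id}+\epsilon M)^{-1}\Lambda^{-1}$ is the transpose of $\epsilon M(\mathrm{Id}+\epsilon M)^{-1}$, whose absolute row sums are at most $1$. It is therefore a contraction of $\ell_1$, and
$$
\sum_i\mathbb E\|R_i\nabla\Psi\|_1\le c(\mathcal A+\mathcal B). \tag{5.7}
$$

*Step 2: the curvature term $\mathcal B$.* By (5.6),
$$
\sum_jg_j\gamma_j=\nabla G\cdot h_i+\epsilon\nabla G\cdot\tilde d-g\cdot d .
$$
The vectors $d$ and $\tilde d$ change sign when $x^1$ and $x^2$ are exchanged. Consequently,
$$
\mathcal B=-\sqrt{1-t}\;\mathbb E[S\cdot\nabla G(y)]+\frac12\sum_i\mathbb E\Big[\Delta g\cdot d-\epsilon\big(\nabla G(y^2)-\nabla G(y^1)\big)\cdot\tilde d\Big]. \tag{5.8}
$$
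To bound the last term, consider the nonnegative function
$$
\theta(z)=\ln g_j(y^1)+a_j(y^1)\cdot(z-y^1)-\ln g_j(z).
$$
By Lemma 4.1, for every real $s$,
$$
0\le\theta(y^2+s\mathbf 1)\le\gamma_j+s\,\mathbf 1\cdot\big(a_j(y^1)-a_j(y^2)\big)+\beta^2s^2 .
$$
Hence $|\mathbf 1\cdot(a_j(y^1)-a_j(y^2))|\le2\beta\sqrt{\gamma_j}$. Since $\partial_jG=\partial_{\mathbf 1}g_j=g_j\,\mathbf 1\cdot a_j$, it follows that
$$
|\partial_jG(y^2)-\partial_jG(y^1)|\le\beta g_j\big(6|d_j|+2\sqrt{\gamma_j}\big).
$$
Substituting into (5.8) yields
$$
\mathcal B\le\sqrt{1-t}\;\mathbb E|S\cdot\nabla G(y)|+\mathcal A+cK\kappa(\mathcal A+\mathcal B). \tag{5.9}
$$

*Step 3: the information term $\mathcal A$.* Let $A$ be the matrix with rows $a_j(y^1)$, and write $\|v\|_g^2=\sum_jg_jv_j^2$. Since $g_jA_{jk}=\partial_kg_j$ is symmetric, $A$ is self-adjoint for this norm. Its operator norm equals its spectral radius, which is at most $3\beta$. Now
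$$
d^{23}=d^{13}-d^{12}=A(x^3-x^2)+\epsilon A\tilde d^{23}-\gamma^{13}+\gamma^{12},
$$
and $\|\epsilon A\tilde d^{23}\|_g\le\frac12\|d^{23}\|_g$. With (5.6), this gives
$$
\|d^{23}\|_g^2\le c\|A(x^3-x^2)\|_g^2+c\kappa^2\sum_jg_j(\gamma_j^{12}+\gamma_j^{13}).
$$
The vector $x^3-x^2$ is independent of $V$, and its covariance matrices sum over $i$ to $2(1-t)\Sigma$. Also, exchangeability and $g_j(y^2)\le2g_j(y^1)$ give $\mathcal A\le2\sum_i\mathbb E\|d^{23}\|_g^2$. Therefore
$$
\mathcal A\le c(1-t)\,\mathbb EI(y)+c\kappa^2\mathcal B. \tag{5.10}
$$
The quantities $\mathcal A$ and $\mathcal B$ are finite. When $K\kappa$ is small, (5.7), (5.9) and (5.10) imply the lemma. ∎

### 5.3. The radial derivative

The second term in Lemma 5.2 involves only two derivatives of $u$, and it is integrable in $t$.

**Lemma 5.3.** $\mathbb E|S\cdot\nabla G(y)|\le cL\bar{\mathsf w}\,t^{-3/4}$.

*Proof.* In the identity $\partial_jG=\partial_{\mathbf 1}g_j$, write $\mathbf 1=\Sigma_j+(\mathbf 1-\Sigma_j)$. The $j$th entry of $\mathbf 1-\Sigma_j$ is zero, so
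$$
S\cdot\nabla G=\sum_jS_j\,\partial_{\Sigma_j}g_j-\sum_{j<k}(1-\Sigma_{jk})(S_j+S_k)g_{jk}. \tag{5.11}
$$
Put $\sigma_{jk}=(1+\Sigma_{jk})^{1/2}+\delta\sqrt L$. Each of $S_j$ and $(S_j+S_k)/\sigma_{jk}$ has variance at most $2$, and is a sum of independent centered terms bounded by $2/\sqrt L$. By Bernstein's inequality,
$$
|S_j|\le c\sqrt L+T_j,\qquad |S_j+S_k|\le\sigma_{jk}(c\sqrt L+T_{jk}),
$$
where the variables $T_j,T_{jk}\ge0$ have $L^2$-norms at most $e^{-3L}$. By Lemma 4.3 and the Cauchy–Schwarz inequality, both $\mathbb E[T_j\chi_j(y)]$ and $\mathbb E[T_{jk}\chi_j(y)]$ are at most $ce^{-3L}t^{-1/4}$.

By Lemma 4.2, the first sum in (5.11) is bounded in absolute value by
$$
ct^{-1/2}\Big(LG+\sum_j\big(\sqrt Le^{-3L}+T_j\big)\chi_j\Big).
$$
At the point $y$, this has expectation at most $cL\bar{\mathsf w}t^{-3/4}$.

For the second sum, put $\omega_{jk}=(1-\Sigma_{jk})\sigma_{jk}g_{jk}\ge0$, and let $F$ be the distribution function of $Y$. By (3.1), $u(x)=\mathbb EF(z)$ with $z=(b+\Xi-x)/\sqrt t$. The case $p=1$ of (4.1) shows that $\Xi_j$ has density at most $\ell^{-1}e^{-|s|/\ell}$. So (4.2) gives $\mathbb Ee^{-z_j^2/4}\le c\sqrt t\,\chi_j(x)$.

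Apply Lemma 9.3 to the part of $\omega_{jk}$ containing $(1+\Sigma_{jk})^{1/2}$, and Lemma 4.1 to the part containing $\delta\sqrt L$. This yields $\omega_{jk}\le c\sqrt{L/t}\,\chi_j$ and
$$
\sum_{j<k}\omega_{jk}(x)\le\frac{cL}t\int_0^{\sqrt{t/L}}G(x-s\mathbf 1)\,ds+c\sqrt L\,G(x)+\frac{ce^{-3L}}{\sqrt t}\sum_j\chi_j(x).
$$
By Lemma 4.3, $\sum_{j<k}\mathbb E\omega_{jk}(y)\le c\bar{\mathsf w}\sqrt{L/t}$. Thus the second sum in (5.11) has expected absolute value at most
$$
cL\bar{\mathsf w}t^{-1/2}+cp^2\sqrt L\,e^{-3L}t^{-3/4}\le cL\bar{\mathsf w}t^{-3/4}. \qquad ∎
$$

### 5.4. Proof of Proposition 3.2

Choose $K=\max\{1,2c_0\}$, and then take $\kappa$ small. By Lemma 5.2, the last term in (4.4) has absolute value at most $\frac13|\epsilon|\,\mathbb E[I(y)+|S\cdot\nabla G(y)|]$. The information in this bound is cancelled by the information in Lemma 5.1, leaving
$$
\operatorname{sgn}(\epsilon)\frac d{dt}\mathbb E\Psi(t,V_t)\ge-c\delta\,\mathbb E\Big[\Big(\sum_j\frac{\eta I_j}{g_j+\eta}+\mu^2G+|S\cdot\nabla G|\Big)(y)\Big].
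$$
Since $\eta g_j^{1/2}/(g_j+\eta)\le\eta^{1/2}$, Lemmas 4.2 and 4.3 give
$$
\mathbb E\sum_j\frac{\eta I_j}{g_j+\eta}(y)\le cL^2\mu^2e^{-2L}\sum_j\mathbb E(\mu\chi_j(y))^{1/2}\le c\mu^2 .
$$
Together with Lemmas 4.3 and 5.3, this shows that
$$
\operatorname{sgn}(\epsilon)\frac d{dt}\mathbb E\Psi(t,V_t)\ge-c\,\delta\,\bar{\mathsf w}\Big(\frac1{t+\ell^2}+\frac L{t^{3/4}}\Big).
$$
Integrate over $[t_1,t_2]$, and use Lemma 5.1 to replace $\mathbb E\Psi$ by $\varphi$ at the two endpoints. The two signs of $\epsilon$ give the two sides of the desired inequality. ∎

## 6. Proof of Proposition 3.3

Here we may lose powers of $p$. Let $|v|_*=(v^\top\Sigma^{-1}v)^{1/2}$, so that
$$
|v_j|\le|v|_*,\qquad|\Sigma_j|_*=1,\qquad\sum_i\mathbb E|\xi_i|_*^2=p .
$$
For a function $F$ on $\mathbb R^p$, define
$$
\|F\|_\circ=\max_i\sup_{x}\mathbb E\big|F(V-\sqrt{1-t}\,\xi_i+x)\big| .
$$
Removing one summand changes the right sides of (4.1) by at most a constant factor. Summing Lemma 9.2 over a grid of mesh $2\ell$ therefore gives
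$$
\|f_j\|_\circ\le c,\qquad\|f_{jk}\|_\circ\le cL(1-\Sigma_{jk}^2)^{-1/2}.
$$
For $h\in\mathbb R^p$, put $h^\perp=h-h_j\Sigma_j$. Then $h^\perp_j=0$ and $|h^\perp_k|\le(1-\Sigma_{jk}^2)^{1/2}|h|_*$. The correlation factors cancel, and we get $\|\partial_{h^\perp}f_j\|_\circ\le cpL|h|_*$.

For $m\le3$, Gaussian integration by parts gives
$$
\big\|\partial_{v_1}\cdots\partial_{v_m}\mathbb EF(\cdot+\sqrt tY)\big\|_\circ\le ct^{-m/2}\|F\|_\circ\prod_{k=1}^m|v_k|_* .
$$
Let $Q_j=\partial_{\Sigma_j}^2g_j$. Since $\partial_h^2-h_j^2\partial_{\Sigma_j}^2=\partial_{h+h_j\Sigma_j}\partial_{h^\perp}$, we obtain
$$
\|\partial_h^2g_j-h_j^2Q_j\|_\circ\le\frac{cpL|h|_*^2}{t^{1/2}},\qquad \|\partial_hQ_j\|_\circ\le\frac{c|h|_*}{t^{3/2}},\qquad \|\partial_h^2\partial_{\Sigma_j}g_j\|_\circ\le\frac{c|h|_*^2}{t^{3/2}}. \tag{6.1}
$$

Now $R_ig_j=\int_0^1(1-s)\,\partial_{h_i}^2g_j(V+sh_i)\,ds$. Let $V^{[i]}$ be $V$ with $\xi_i$ replaced by $\xi_i''$, and put $m_i=|\xi_i|_*+|\xi_i'|_*+|\xi_i''|_*$. Conditioning on these three vectors and using the first two bounds in (6.1), we get
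$$
\mathbb E\big|R_ig_j-\tfrac12h_{ij}^2Q_j(V^{[i]})\big|\le c\big(pLt^{-1/2}+\delta t^{-3/2}\big)\mathbb Em_i^2,
$$
where we also used $h_{ij}^2\le2\delta m_i$. The vector $V^{[i]}$ has the law of $V$ and is independent of $(\xi_i,\xi_i')$. Moreover, $\sum_i\mathbb E|\xi'_{ij}|h_{ij}^2\le2\delta$ and $\sum_i\mathbb Em_i^2\le9p$. Hence (4.4) with $\Psi=u$ yields
$$
|\varphi'(t)|\le c\delta\sum_j|\mathbb EQ_j(V)|+cp^3L\,\delta t^{-1/2}+cp^2\delta^2t^{-3/2}. \tag{6.2}
$$
Finally, apply (4.3) to $F=\partial_{\Sigma_j}g_j$. Lemmas 4.2 and 4.3 and the third bound in (6.1) give
$$
|\mathbb EQ_j(V)|\le ct^{-1/2}\,\mathbb E[|S_j|\chi_j(V)]+cp\,\delta t^{-3/2}\le ct^{-3/4}+cp\,\delta t^{-3/2}.
$$
Substituting into (6.2) and using $p^3L\le e^{4L}$ completes the proof. ∎

## 7. Proof of Theorem 2.2

We use coordinatewise truncation, as in CCKK. The normalization implies $\nu\ge1/2$. Put
$$
\tau=\nu(8\log n)^{1/q},\qquad \lambda=\frac{\log^{1-1/q}(n)}{2\nu},\qquad s=\frac{\tau L}{\sqrt n}.
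$$
We must prove the bound $cs\mathsf w$, so we may assume that $s$ is small.

Let $X'_{ij}$ be obtained by clipping $X_{ij}$ to $[-\tau,\tau]$ and then centering. Write $S_n=S'+S''$, where $S'=n^{-1/2}\sum_iX_i'$. Let $(Y',Y'')$ be a centered Gaussian vector with the covariance of $(S',S'')$, and take $Y=Y'+Y''$.

Put $U_{ij}=(|X_{ij}|-\tau)_+$. When $|x|>\tau$, we have $\lambda|x|\le\frac12|x/\nu|^q$. Thus
$$
\mathbb Ee^{\lambda U_{ij}}\le1+2e^{-(\tau/\nu)^q/2}\le1+2n^{-4},
$$
which implies $\mathbb EU_{ij}\le2n^{-4}/\lambda$ and $\mathbb EU_{ij}^2\le16\nu^2n^{-4}$. By Markov's inequality and a union bound, $\max_j\sum_iU_{ij}\le(L+\log n)/\lambda$ with probability at least $1-e^2/n$. Since $|X_{ij}-X_{ij}'|\le U_{ij}+\mathbb EU_{ij}$, it follows that
$$
\mathbb P(\|S''\|_\infty>cs)\le c/n.
$$
Each $Y_j''$ has standard deviation at most $4\nu n^{-2}$. Hence $\mathbb E\|Y''\|_\infty\le cs/n$ and $\mathbb P(\|Y''\|_\infty>s)\le c/n$. It also follows that each $Y'_j$ has standard deviation at least $1/2$, and that $\mathbb E\|Y'\|_\infty\le c\mathsf w$.

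After standardizing the coordinates, Theorem 2.1 applies with $B=4\tau$. It bounds the distance between $S'$ and $Y'$ over $\mathscr R$ by $cs\mathsf w$.

For a compact rectangle $A$, let $A^+$ and $A^-$ be obtained by moving every face outward and inward, respectively, by a large enough multiple of $s$. Passing from $S_n$ to $S'$, then to $Y'$, and then to $Y$, we find
$$
\mathbb P(Y\in A^-)-cs\mathsf w-c/n\le\mathbb P(S_n\in A)\le\mathbb P(Y\in A^+)+cs\mathsf w+c/n .
$$
Lemma 9.1 applied to $(Y,-Y)$ gives $\mathbb P(Y\in A^+\setminus A^-)\le cs\mathsf w$. Since $1/n\le cs\mathsf w$, the proof is complete. ∎

## 8. Proof of Theorem 2.3

Coordinates may be repeated, so it is enough to construct an example in dimension at most $p$. We may assume $\log p\le\sqrt n$. Otherwise replace $p$ by $\lfloor e^{\sqrt n}\rfloor$, for which the minimum in the theorem is bounded below by a constant.

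Put $k=\lfloor\sqrt{p/2}\rfloor$. In this section, $L=\log k$, which is of the same order as $\log p$. Let $\theta\in(0,1/64]$ be an absolute constant to be chosen, and define
$$
\tau=\min\Big\{\frac\nu2\ln^{1/q}\Big(1+\frac n{\theta L}\Big),\ \frac{\sqrt n}{L^{3/2}}\Big\},\qquad \sigma^2=1-\frac{\tau^2\theta L}n,\qquad s=\frac{\tau L}{\sqrt n}\le\frac1{\sqrt L}.
$$
Let $N_1,\dots,N_k$ be standard Gaussian, let $\varepsilon_1,\dots,\varepsilon_k$ be uniform signs, and let $J$ be Bernoulli with mean $\theta L/n$, all independent. Let $X_1$ have the $2k^2$ coordinates
$$
\sigma N_a\pm\tau J\varepsilon_j,\qquad 1\le a,j\le k .
$$
These are centered and have unit variance. Their $\psi_q$-norms are at most $2+\tau\ln^{-1/q}(1+n/(\theta L))\le\nu$.

Let $Z=\sigma\max_aN_a$. The largest coordinates of $S_n$ and $Y$ have the laws of $Z+U$ and $Z+U'$, respectively, where $U$ and $U'$ are independent of $Z$ and
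$$
U=\frac\tau{\sqrt n}\max_j\Big|\sum_iJ_i\varepsilon_{ij}\Big|,\qquad U'=\tau\sqrt{\frac{\theta L}n}\max_j|N_j'| .
$$
Here $(J_i,(\varepsilon_{ij})_j)$ are independent copies of $(J,(\varepsilon_j)_j)$, and the $N'_j$ are independent standard Gaussian variables. Clearly $\mathbb EU\le\theta s$.

Standard facts about maxima of independent Gaussian variables provide absolute constants $c_1\le1\le c_2$ and a number $z$ such that, with $r=c_2/\sqrt L$,
$$
\mathbb P(U'\ge c_1\sqrt\theta\,s)\ge1/2,\qquad \mathbb P(|Z-z|\le r)\ge1/2 .
$$
Let $h$ be the map that clips a number to $[z-r,z+2r]$. For $a\ge0$,
$$
\tfrac12\min\{a,r\}\le\mathbb Eh(Z+a)-\mathbb Eh(Z)\le a .
$$
Since $s\le r$, the choice $\sqrt\theta=c_1/8$ gives
$$
\mathbb Eh(Z+U')-\mathbb Eh(Z+U)\ge\tfrac14c_1\sqrt\theta\,s-\theta s=\theta s .
$$
The left side is at most $3r$ times the Kolmogorov distance between the two maxima. That distance is therefore at least $cs\sqrt L=c\tau L^{3/2}/\sqrt n$. Finally, $L\le\sqrt n$ implies $\ln(1+n/(\theta L))\ge\frac12\log n$, which gives the result. ∎

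## 9. Background results

The first lemma is a known form of Nazarov's inequality that retains the Gaussian width. It holds for singular $\Sigma$ as well, and we include a short proof.

**Lemma 9.1.** *For $z\in\mathbb R^p$ and $s\ge0$, we have $\mathbb P(Y\le z+s\mathbf 1)-\mathbb P(Y\le z)\le s\mathsf w$.*

*Proof.* For $\lambda>0$, let $\pi_0=(1+\sum_ke^{\lambda(Y_k-z_k)})^{-1}$ and $\pi_j=\pi_0e^{\lambda(Y_j-z_j)}$. Gaussian integration by parts gives
$$
\mathbb E[Y_j\pi_j]=\lambda\,\mathbb E\Big[\pi_j\Big(1-\sum_{k=1}^p\Sigma_{jk}\pi_k\Big)\Big]\ge\lambda\,\mathbb E[\pi_j\pi_0].
$$
The derivative of $\mathbb E\pi_0$ as $z$ moves along $\mathbf 1$ equals $\lambda\sum_{j\ge1}\mathbb E[\pi_j\pi_0]$, and so it is at most $\mathsf w$. Integrate, and let $\lambda\to\infty$. ∎

The last two lemmas use the setting of Section 3.

**Lemma 9.2.** *Let $t\le1/2$ and $a\ge\ell$. Let $J$ be a set of one or two indices, with corresponding covariance submatrix $\Sigma_{JJ}$. For every $x$,*
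$$
\mathbb P\big(\max_{j\in J}|V_j-x_j|\le a\big)\le c\,a^{|J|}(\det\Sigma_{JJ})^{-1/2}.
$$

*Proof.* The concentration inequality of Esseen (1968) bounds this probability by
$$
c\,a^{|J|}\int_{\|s\|_\infty\le1/a}|\mathbb Ee^{\mathrm is\cdot V_J}|\,ds.
$$
For such $s$, we have $|s\cdot(h_i)_J|\le4\delta/\ell\le1$. Since $\cos v\le e^{-v^2/3}\le 1-v^2/4$ on $[-1,1]$,
$$
|\mathbb Ee^{\mathrm is\cdot V_J}|^2=\prod_i\mathbb E\cos(s\cdot(h_i)_J)\le\exp\big(-\tfrac14s^\top\Sigma_{JJ}s\big).
$$
Now extend the integral to all of $\mathbb R^{J}$. ∎

**Lemma 9.3.** *Let $F(z)=\mathbb P(Y\le z)$. For $j\ne k$, put $F^*_{jk}=(1-\Sigma_{jk})(1+\Sigma_{jk})^{1/2}\partial_j\partial_kF$. Then $0\le F_{jk}^*(z)\le e^{-z_j^2/4}$, and*
$$
\sum_{j<k}F^*_{jk}(z)\le cL\big\{F(z+L^{-1/2}\mathbf 1)-F(z)\big\}+e^{-3L}\sum_je^{-z_j^2/4}.
$$

*Proof.* Write $Y_j=v_j\cdot N$, where $N$ is standard Gaussian in $\mathbb R^p$ and $v_1,\dots,v_p$ are linearly independent unit vectors. Let $P=\{x:v_m\cdot x\le z_m\text{ for all }m\}$.

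Let $\theta_{jk}$ be the angle between $v_j$ and $v_k$. Let $o_{jk}$ be the point in their span with $v_j\cdot o_{jk}=z_j$ and $v_k\cdot o_{jk}=z_k$. Put $\mathsf q_{jk}=\mathbb P(Y\le z\mid Y_j=z_j,Y_k=z_k)$. Then
$$
\partial_j\partial_kF(z)=\frac{\mathsf q_{jk}\,e^{-\|o_{jk}\|_2^2/2}}{2\pi\sin\theta_{jk}},\qquad\text{and so}\qquad F^*_{jk}(z)\le\frac{\theta_{jk}}{2\pi}\,\mathsf q_{jk}\,e^{-\|o_{jk}\|_2^2/2}.
$$
As $\|o_{jk}\|_2\ge|z_j|$, the first claim follows. It also follows that each pair with $\|o_{jk}\|_2>4\sqrt L$ contributes at most $e^{-4L}e^{-z_j^2/4}$ to the sum.

For each remaining pair, let $C_{jk}$ be the set of points $x+av_j+a'v_k$ such that $x\in P$ lies on both faces $j$ and $k$, $a,a'>0$, and $\|av_j+a'v_k\|_2\le L^{-1/2}$. The nearest point of $P$ to such a point is $x$. By linear independence, the sets $C_{jk}$ are therefore disjoint. Their union has Gaussian measure at most $F(z+L^{-1/2}\mathbf 1)-F(z)$.

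The set $C_{jk}$ is the product of a planar sector with apex $o_{jk}$ and area $\theta_{jk}/(2L)$, and a set of Gaussian measure $\mathsf q_{jk}$ in the orthogonal complement. On the sector, the planar Gaussian density is at least $ce^{-\|o_{jk}\|_2^2/2}$. Hence $F_{jk}^*(z)\le cL\,\mathbb P(N\in C_{jk})$, and summing over pairs completes the proof. ∎
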